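\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\DL}{\operatorname{DL}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title[Deligne-Lusztig induction by counting points]
{Deligne-Lusztig induction and the choice of parabolic:\\
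a proof by counting points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By counting points modulo an auxiliary prime, we give a short proof of the
theorem of Gaitsgory, Rozenblyum and Varshavsky that Deligne-Lusztig
induction of characters does not depend on the parabolic.
\end{abstract}


\maketitle

\tableofcontents

\section*{Introduction}

\ssec{What is proved here?}

Fix a connected reductive group $G$ over $\overline\BF_q$, defined over
$\BF_q$, with Frobenius endomorphism $F$. Fix also an $F$-stable Levi
subgroup $M\subset G$.

\sssec{}

Every parabolic $P$ with Levi factor $M$, whether $F$-stable or not, gives a
Deligne-Lusztig functor $\DL_P$, which takes complexes of representations of
$M^F$ to complexes of representations of $G^F$. On class functions it induces
a linear map
\begin{equation} \label{e:map}
\ch(\DL_P):\Cl(M^F)\to \Cl(G^F).
\end{equation}

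The functor varies with $P$. Gaitsgory, Rozenblyum and Varshavsky proved in
\cite[Theorem 8.7.2]{GRV} that \emph{the map \eqref{e:map} does not}, as had
been conjectured by Lusztig \cite{Lu1}.

\sssec{}

We give a new proof of this statement (Theorem \ref{t:main}), with no
restriction on $G$, $M$ or $q$. It uses Lang's theorem, the Bruhat
decomposition, elementary character theory, and the two classical facts about
\'etale cohomology recalled in Sect.~\ref{sss:facts}.

\begin{rem}
When $M$ is a torus the theorem is in \cite{DL}, and for large $q$ it follows
from the theory of character sheaves \cite{Lu2,Lu3}. It is also a consequence
of the Mackey formula. Bonnaf\'e and Michel \cite{BM} established that formula,
with the help of a computer, unless $q=2$ and $G$ has a factor of type
${}^2E_6$, $E_7$ or $E_8$; further cases are in \cite{Tay}.

The proof in \cite{GRV} is the first that covers all cases. It uses traces in
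a $3$-category to compare \eqref{e:map} with induction of character sheaves
\cite[Corollary 8.4.8]{GRV}, and then shows that the intertwining isomorphisms
between the induction functors are transitive. We neither use nor reprove
these two results.

Cotner \cite{Co1} has since proved the Mackey formula in general. His argument
takes \cite[Theorem 8.7.2]{GRV} as an input, for which Theorem \ref{t:main}
can now be substituted.
\end{rem}

\ssec{How the proof goes}

\sssec{}

The map \eqref{e:map} is determined by certain Lefschetz numbers $\CL_P(g,m)$.
They are integers, so it is enough to compare them modulo every large prime
$r$.

\medskip

For a sufficiently divisible $n$, the number $\CL_P(g,m)$ is congruent modulo
$r$ to the number of points of a variety over $\BF_{q^n}$. Shintani descent
writes the latter as a linear combination of the traces
\begin{equation} \label{e:traces}
\Tr(S_P\,\sigma,\rho).
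\end{equation}
Here $\rho$ is an $F$-stable irreducible representation of $G(\BF_{q^n})$,
$S_P$ is the sum of the $\BF_{q^n}$-points of the unipotent radical of $P$,
and $\sigma$ is the Frobenius multiplied by an element of $M(\BF_{q^n})$.
The coefficients are algebraic integers. Neither they nor $\sigma$ depend
on $P$.

\sssec{}

Let $A$ be the $r$-torsion subgroup of the connected center of $M$; its points
are rational over $\BF_{q^n}$. Two facts about $A$ drive the proof:

\begin{itemize}
\item It centralizes no non-trivial element of the unipotent radical of $P$;
\item It acts trivially on the image of $S_P$ in $\rho$, \emph{because $\rho$
is $F$-stable}.
\end{itemize}

Given two parabolics, expand either factor of $S_{P_1}S_{P_2}$ as a sum and
collect the terms into $A$-orbits. Modulo $r$ only the identity element
survives, so
$$\Tr(S_{P_1}\sigma,\rho)\equiv \Tr(S_{P_1}S_{P_2}\sigma,\rho)\equiv
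\Tr(S_{P_2}\sigma,\rho).$$

\begin{rem}
The individual tools are not new. Shintani descent originates in \cite{Sh}.
Its use to express point counts on Deligne-Lusztig varieties by traces such as
\eqref{e:traces} is due to Asai \cite{As} and Digne-Michel \cite{DM1}, and
Lemma \ref{l:Shintani} is a version of their formula. The proof of
Proposition \ref{p:trivial} adapts Harish-Chandra's argument for the
uniqueness of cuspidal support, see \cite[Chapter 6]{DM2}.

Discarding the non-trivial orbits of an $r$-group is the principle behind the
Brauer homomorphism and Smith theory, cf.\ \cite{TV}. The closest earlier use
of it that we know is in \cite{Co2}. There the ground field is enlarged until
a torus acquires points of large prime order, and Tate cohomology with respect
to such a point is related to Lusztig restriction.

What we add is the observation that Propositions \ref{p:trivial} and
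\ref{p:congr} remove $P$ from the point count modulo $r$.
\end{rem}

\ssec{Organization of the paper}

Sect.~\ref{s:count} passes from Lefschetz numbers to the traces
\eqref{e:traces}. Sect.~\ref{s:stable} proves the second of the above facts
about $A$. Sect.~\ref{s:indep} derives the congruence, and from it the theorem.

\ssec{Notation and conventions}

\sssec{Groups} \label{sss:groups}

Varieties are identified with their sets of $\overline\BF_q$-points. We fix an
$F$-stable maximal torus $T\subset M$. For a parabolic $Q\supset T$, we write
$N(Q)$ for its unipotent radical and $M_Q$ for its Levi factor containing $T$.
The connected center of a group $L$ is denoted $Z^0(L)$.

\medskip

Recall (see \cite[Chapters 1 and 2]{DM2}) that for parabolics $Q,Q'\supset T$,
the group $R=Q'\cap M_Q$ is a parabolic of $M_Q$, with $N(R)=N(Q')\cap M_Q$.
The product $R\cdot N(Q)$ is then a parabolic of $G$, with the same Levi factor
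as $R$ and with unipotent radical $N(R)\cdot N(Q)$.

\sssec{Numbers}

We write $p$ for the characteristic of $\BF_q$. Class functions in
\eqref{e:map} take values in $\overline\BQ_\ell$, for a prime $\ell\neq p$.
All other representations of finite groups will be complex.

\medskip

Two algebraic integers are congruent modulo $r$ if their difference is $r$
times an algebraic integer; for elements of $\BZ$ this is the usual notion.
An assertion holds for \emph{sufficiently divisible} $n$ if it holds for all
positive multiples of some positive integer.

\section{From Lefschetz numbers to traces} \label{s:count}

Here we express the map $\ch(\DL_P)$, modulo a prime, through the characters
of $G$ over a large finite field. Throughout the section, $P$ is a parabolic
with Levi factor $M$.

\ssec{The Lefschetz numbers}

\sssec{} \label{sss:facts}

Let $X$ be an affine variety over $\overline\BF_q$, and let $\gamma$ be an
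automorphism of $X$ of finite order. We need the following facts, for which see
\cite[Proposition 3.3]{DL} and its proof.

\medskip

\noindent(a) The number
$\CL(\gamma,X):=\sum_i(-1)^i\Tr(\gamma^*,H^i_c(X,\BQ_\ell))$ is an integer,
and is the same for all primes $\ell\neq p$.

\medskip

\noindent(b) If $\Phi$ is the Frobenius of a model of $X$ over a finite field,
and $\Phi$ commutes with $\gamma$, then
$$|X^{\gamma\Phi}|=\sum_i(-1)^i\Tr((\gamma\Phi)^*,H^i_c(X,\BQ_\ell)).$$
This is Grothendieck's trace formula, $\gamma\Phi$ being the Frobenius of
another model.

\sssec{}

Consider Lusztig's variety
$$Y_P:=\{x\in G\mid x^{-1}F(x)\in N(P)\}.$$
The group $G^F\times M^F$ acts on it by $(g,m)\cdot x=gxm^{-1}$. Put
$$\CL_P(g,m):=\CL((g,m),Y_P)\in\BZ.$$
The map \eqref{e:map} is given by
\begin{equation} \label{e:formula}
\ch(\DL_P)(f)(g)=\frac{1}{|M^F|}\sum_{m\in M^F}\CL_P(g,m)\,f(m).
\end{equation}

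\begin{rem}
Formula \eqref{e:formula} is the classical definition. The functor of
\cite[Sect. 3.4]{GRV} is obtained by tensoring with the Borel-Moore homology of
$$Y_P/(N(P)\cap F^{-1}(N(P)))$$
and taking $M^F$-invariants. It leads to the same formula. Indeed, dividing by
a free action of a connected unipotent group shifts $H^*_c$ by an even integer,
and dualizing does not change a virtual character with integer values.
\end{rem}

\ssec{Reduction modulo a prime}

\sssec{}

Fix $(g,m)\in G^F\times M^F$. For $n\geq 1$, set
$$c_P(n):=|\{x\in Y_P\mid gF^n(x)m^{-1}=x\}|.$$

\begin{lem} \label{l:mod r}
Let $r\neq p$ be a prime. For sufficiently divisible $n$, we have
$$\CL_P(g,m)\equiv c_P(n) \pmod r.$$
\end{lem}

\begin{proof}
Choose $d\geq 1$ with $F^d(P)=P$. Then $Y_P$ is defined over $\BF_{q^d}$, and
its Frobenius $F^d$ commutes with $\gamma=(g,m)$. By Sect.~\ref{sss:facts}(a),
we may compute $\CL_P(g,m)$ with coefficients in $\BQ_r$.

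The image of $H^i_c(Y_P,\BZ_r)$ in $H^i_c(Y_P,\BQ_r)$ is a lattice $\Lambda^i$,
on which $\gamma$ and $F^d$ act by automorphisms. The group
$\bigoplus_i\Lambda^i/r\Lambda^i$ is finite, so $F^n$ acts on it trivially for
sufficiently divisible $n$. The traces of $\gamma F^n$ and $\gamma$ on each
$\Lambda^i$ are then congruent modulo $r$. Now apply
Sect.~\ref{sss:facts}(b).
\end{proof}

\ssec{Shintani descent}

\sssec{} \label{sss:Gamma}

Let $n$ be such that $T$ splits over $\BF_{q^n}$. Then every parabolic
$Q\supset T$ is $F^n$-stable, and so are $M_Q$ and $N(Q)$. Put
$$\Gamma:=G^{F^n},\qquad U_Q:=N(Q)^{F^n},\qquad
S_Q:=\sum_{u\in U_Q}u\in\BC[\Gamma].$$

Form the finite group $\widetilde\Gamma:=\Gamma\rtimes\langle\phi\rangle$,
where $\phi$ has order $n$ and $\phi x\phi^{-1}=F(x)$ for $x\in\Gamma$.

\medskip

Let $\Irr(\Gamma)^F$ be the set of isomorphism classes of irreducible
representations $\rho$ of $\Gamma$ with $\rho\circ F\simeq\rho$. Each of them
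extends to $\widetilde\Gamma$: by Schur's lemma, an intertwiner between $\rho$
and $\rho\circ F$ can be rescaled to have $n$-th power $1$. We fix one
extension, and call it $\rho$ again.

\sssec{}

The point count now takes the following form.

\begin{lem} \label{l:Shintani}
There are elements $s\in\Gamma\phi$ and $\sigma\in M^{F^n}\phi$, depending on
$g$, $m$ and $n$ but not on $P$, such that
\begin{equation} \label{e:Shintani}
c_P(n)=\sum_{\rho\in\Irr(\Gamma)^F}\Tr(s^{-1},\rho)\cdot\Tr(S_P\,\sigma,\rho).
\end{equation}
\end{lem}

\begin{proof}
By Lang's theorem, there are $\xi\in G$ and $\eta\in M$ with $F^n(\xi)=\xi g$
and $F^n(\eta)=\eta m$. Since $F$ fixes $g$ and $m$, the elements
$$g':=\xi F(\xi)^{-1} \quad\text{and}\quad m':=\eta F(\eta)^{-1}$$
are fixed by $F^n$. Take $s:=g'\phi$ and $\sigma:=m'\phi$.

\medskip

Substitute $x=\xi^{-1}y\eta$. The equation $gF^n(x)m^{-1}=x$ becomes
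$y\in\Gamma$, and for such $y$ we have
$$\eta\cdot x^{-1}F(x)\cdot\eta^{-1}=y^{-1}g'F(y)\,m'^{-1}
=y^{-1}sy\,\sigma^{-1}\in\Gamma.$$
As $\eta$ normalizes $N(P)$, we find that $x\in Y_P$ if and only if
$y^{-1}sy\in U_P\sigma$. Thus
$$c_P(n)=\sum_{u\in U_P}|\{y\in\Gamma\mid s^{-1}y\,u\sigma=y\}|.$$

The summand is the trace of the operator $y\mapsto s^{-1}y\,u\sigma$ on
$$\BC[\Gamma]=\bigoplus_{\rho\in\Irr(\Gamma)}\End(\rho).$$
This operator is conjugation by $\phi^{-1}$ composed with left and right
multiplications by elements of $\Gamma$. It therefore permutes the direct
summands, and preserves exactly those with $\rho\in\Irr(\Gamma)^F$. On such a
summand it is the map $X\mapsto\rho(s^{-1})X\rho(u\sigma)$, whose trace is
$\Tr(s^{-1},\rho)\cdot\Tr(u\sigma,\rho)$. Summing over $\rho$ and $u$ gives
\eqref{e:Shintani}.
\end{proof}

\section{Frobenius-stable representations} \label{s:stable}

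Only $F$-stable representations enter \eqref{e:Shintani}. We now show that this
constrains the action of the center of a Levi subgroup on their Harish-Chandra
restrictions.

\ssec{The action of the \texorpdfstring{$r$}{r}-torsion}

\sssec{} \label{sss:r and n}

Let $r\neq p$ be a prime that \emph{does not divide} $|G^F|$. Let $n$ be such
that $T$ splits over $\BF_{q^n}$ and $r$ divides $q^n-1$. We keep the notation
of Sect.~\ref{sss:Gamma}.

\medskip

For a parabolic $Q\supset T$, put
$$A_Q:=\{a\in Z^0(M_Q)\mid a^r=1\}.$$
This is a finite $r$-group. It lies in $\Gamma$, because $F^n$ acts on $T$ by
$t\mapsto t^{q^n}$, and it normalizes $U_Q$.

\begin{prop} \label{p:trivial}
For every $\rho\in\Irr(\Gamma)^F$ and every parabolic $Q\supset T$, the group
$A_Q$ acts trivially on $\rho^{U_Q}$.
\end{prop}

\begin{rem}
For a torus, this says that an $F$-stable character of $T^{F^n}$ is trivial on
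the $r$-torsion. The reason is that $a\mapsto a^{-1}F(a)$ is a bijection of the
$r$-torsion onto itself. In general we reduce to the same reason, with $F$
twisted by an element of the Weyl group.
\end{rem}

\ssec{Proof of Proposition \ref{p:trivial}}

\sssec{}

For a character $\omega$ of $A_Q$, consider the idempotent
$$e_{Q,\omega}:=\frac{1}{|A_Q|\,|U_Q|}\sum_{a\in A_Q,\;u\in U_Q}
\omega(a)^{-1}\,au\in\BC[\Gamma].$$
It projects $\rho$ onto the $\omega$-eigenspace of $A_Q$ in $\rho^{U_Q}$.
It commutes with $Q^{F^n}$, since $A_Q$ is central in $M_Q$, and it satisfies
\begin{equation} \label{e:absorb}
e_{Q,\omega}\cdot au=\omega(a)\,e_{Q,\omega},\qquad a\in A_Q,\ u\in U_Q.
\end{equation}

Suppose that the proposition fails for $\rho$. Among the pairs $(Q,\omega)$ with
$$\omega\neq1\quad\text{and}\quad E:=e_{Q,\omega}\,\rho\neq0,$$
choose one for which $L:=M_Q$ has the smallest dimension. The subspace $E$ is
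stable under $Q^{F^n}$.

\sssec{Using the Frobenius}

The operator $\phi\,e_{Q,\omega}\,\phi^{-1}$ on $\rho$ is non-zero, and it
commutes with $F(Q)^{F^n}$. The $\Gamma$-translates of $E$ span $\rho$, so
there is $x\in\Gamma$ with
$$\phi\,e_{Q,\omega}\,\phi^{-1}\,xE\neq0.$$

By the Bruhat decomposition, $x\in F(Q)^{F^n}\cdot w^{-1}\cdot Q^{F^n}$ for
some $w\in\Gamma$ that normalizes $T$. We may therefore replace $x$ by
$w^{-1}$. Multiplying by $w$ on the left, we get
$$(w\phi)\,e_{Q,\omega}\,(w\phi)^{-1}E\neq0.$$

Conjugation by $w\phi$ is the restriction to $\Gamma$ of the bijective
endomorphism $F_w:=\Ad(w)\circ F$ of $G$, which preserves $T$. Put
$Q':=F_w(Q)$, and let $\omega':=\omega\circ F_w^{-1}$, a character of
$A_{Q'}=F_w(A_Q)$. We have shown that
\begin{equation} \label{e:nonzero}
e_{Q',\omega'}\,E\neq0.
\end{equation}

\sssec{Using minimality}

We next prove that $F_w(L)=L$.

\medskip

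Suppose that $R:=Q'\cap L$ is a proper subgroup of $L$. By
Sect.~\ref{sss:groups}, the group $Q_1:=R\cdot N(Q)$ is a parabolic with
$T\subset M_{Q_1}\subsetneq L$, so that $A_Q\subset A_{Q_1}$. Moreover,
$$U_{Q_1}=V\cdot U_Q,\qquad\text{where }V:=U_{Q'}\cap L.$$

Hence $E^V\subset\rho^{U_{Q_1}}$. By minimality, $A_Q$ acts trivially on the
latter space, whereas it acts on $E$ by $\omega\neq1$. So $E^V=0$. As $E$ is
$V$-stable, averaging over $V$ annihilates $E$. Since $V\subset U_{Q'}$,
formula \eqref{e:absorb} shows that $e_{Q',\omega'}$ annihilates $E$ too. This
contradicts \eqref{e:nonzero}.

\medskip

Thus $L\subset Q'$. The set of roots of $L$ is stable under
$\alpha\mapsto-\alpha$, so in fact $L\subset M_{Q'}=F_w(L)$. The two groups are
connected and have the same dimension, so they are equal.

\sssec{Using the assumption on $r$}

We now know that $A_{Q'}=A_Q$. This group acts on $E$ by $\omega$, so
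\eqref{e:absorb} and \eqref{e:nonzero} force $\omega'=\omega$. In other words,
$\omega$ is trivial on the image of the homomorphism
\begin{equation} \label{e:Lang}
A_Q\to A_Q,\qquad a\mapsto a^{-1}F_w(a).
\end{equation}

The kernel of \eqref{e:Lang} is an $r$-subgroup of $G^{F_w}$. By Lang's
theorem, $w=h^{-1}F(h)$ for some $h\in G$, and conjugation by $h$ identifies
$G^{F_w}$ with $G^F$. Since $r$ does not divide $|G^F|$, the kernel is trivial.
So \eqref{e:Lang} is surjective and $\omega=1$, contrary to our choice.

\hfill$\square$\,[Proposition \ref{p:trivial}]

\section{Changing the parabolic} \label{s:indep}

It remains to compare the traces in \eqref{e:Shintani} for two parabolics
$P_1$ and $P_2$ with Levi factor $M$.

\ssec{The congruence}

\sssec{}

For a prime $r\neq p$, let $A$ be the $r$-torsion subgroup of $Z^0(M)$. Call
$r$ \emph{admissible} if it does not divide $|G^F|$, and if the only element of
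$N(P_i)$ centralized by $A$ is $1$, for $i=1,2$.

\begin{lem} \label{l:admissible}
All but finitely many primes are admissible.
\end{lem}

\begin{proof}
As a variety with an action of $T$, the group $N(P_i)$ is a product of root
subgroups. Each root $\alpha$ that occurs restricts to a non-zero element of
the character lattice of $Z^0(M)$, because $M$ is the centralizer of this
torus. That element is divisible by only finitely many primes. For any other
prime $r\neq p$, the root $\alpha$ is non-trivial on $A$, so $A$ centralizes no
non-trivial element of its root subgroup.
\end{proof}

\sssec{}

Let $r$ be admissible, and let $n$ be as in Sect.~\ref{sss:r and n}. Note that
$A_{P_1}=A_{P_2}=A$.

\begin{prop} \label{p:congr}
For $\rho\in\Irr(\Gamma)^F$ and $\sigma\in M^{F^n}\phi$, we have
$$\Tr(S_{P_1}\sigma,\rho)\equiv\Tr(S_{P_2}\sigma,\rho)\pmod r.$$
\end{prop}

\begin{proof}
Write $S_i$ for the operator by which $S_{P_i}$ acts on $\rho$, and omit $\rho$
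from the traces. The operator $S_i$ commutes with $A$, and its image is
$\rho^{U_{P_i}}$. Hence, by Proposition \ref{p:trivial},
\begin{equation} \label{e:aS}
aS_i=S_i=S_ia,\qquad a\in A.
\end{equation}

We expand the same trace in two ways:
\begin{equation} \label{e:two ways}
\sum_{u\in U_{P_2}}\Tr(S_1u\sigma)=\Tr(S_1S_2\sigma)
=\sum_{u\in U_{P_1}}\Tr(uS_2\sigma).
\end{equation}
All the summands are algebraic integers, being sums of character values of the
finite group $\widetilde\Gamma$.

\medskip

The element $\sigma$ normalizes $A$, since $M$ is $F$-stable. So for $a\in A$,
formula \eqref{e:aS} and the cyclicity of the trace give
\begin{align*}
\Tr(S_1\cdot aua^{-1}\cdot\sigma)
&=\Tr\bigl((\sigma^{-1}a^{-1}\sigma)\,S_1u\sigma\bigr)=\Tr(S_1u\sigma),\\
\Tr(aua^{-1}\cdot S_2\,\sigma)
&=\Tr\bigl(uS_2\,(\sigma a\sigma^{-1})\,\sigma\bigr)=\Tr(uS_2\sigma).
\end{align*}
Thus, on both sides of \eqref{e:two ways}, the summand is constant on the
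orbits of $A$ acting by conjugation.

\medskip

Since $A$ is an $r$-group and $r$ is admissible, every orbit other than $\{1\}$
has cardinality divisible by $r$. Modulo $r$, each side of \eqref{e:two ways}
therefore reduces to its term with $u=1$. These terms are $\Tr(S_1\sigma)$ and
$\Tr(S_2\sigma)$, respectively.
\end{proof}

\ssec{The main theorem}

\sssec{}

We can now prove \cite[Theorem 8.7.2]{GRV}.

\begin{thm} \label{t:main}
Let $G$ be a connected reductive group defined over $\BF_q$, let $M$ be an
$F$-stable Levi subgroup, and let $P_1$ and $P_2$ be any two parabolics with
Levi factor $M$. Then
$$\ch(\DL_{P_1})=\ch(\DL_{P_2})$$
as maps $\Cl(M^F)\to\Cl(G^F)$.
\end{thm}

\begin{proof}
By \eqref{e:formula}, it is enough to show that
$\CL_{P_1}(g,m)=\CL_{P_2}(g,m)$ for every $(g,m)\in G^F\times M^F$.

\medskip

Let $r$ be an admissible prime. Take $n$ sufficiently divisible that the
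conditions of Sect.~\ref{sss:r and n} hold, and that Lemma \ref{l:mod r}
applies to both $P_1$ and $P_2$.

\medskip

Lemma \ref{l:Shintani} expresses $c_{P_1}(n)$ and $c_{P_2}(n)$ using the same
elements $s$ and $\sigma$. The coefficients $\Tr(s^{-1},\rho)$ in
\eqref{e:Shintani} are algebraic integers, so Proposition \ref{p:congr} shows
that the two expressions are congruent modulo $r$. Hence
$$\CL_{P_1}(g,m)\equiv c_{P_1}(n)\equiv c_{P_2}(n)\equiv\CL_{P_2}(g,m)
\pmod r.$$

The two outer integers do not depend on $r$. By Lemma \ref{l:admissible}, their
difference is divisible by infinitely many primes, so it is zero.
\end{proof}

\begin{rem}
The proof applies equally to an endomorphism $F$ some power of which is a
Frobenius, and so covers the Suzuki and Ree groups. One uses Steinberg's form
of Lang's theorem, and takes $n$ such that $F^n$ is a Frobenius for which $T$
is split and has rational $r$-torsion.
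\end{rem}

\end{document}
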